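\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb}
\usepackage[margin=2.3cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Lring}{\mathfrak{L}_{\rm ring}}
\newcommand{\Lval}{\mathfrak{L}_{\rm val}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\perf}{{\rm perf}}
\newcommand{\ol}{\overline}
\newcommand{\ls}[1]{(\!(#1)\!)}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Th}{Th}

\numberwithin{equation}{section}

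\title[The completions of the perfect hull of a global function field]{On the first-order theory of the completions of the perfect hull of a global function field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We axiomatise the full first-order theory, with parameters, of each, of all, and of almost all completions of the perfect hull of a global function field, and we show that these theories are decidable. No form of resolution of singularities is assumed. The same method proves the decidability of the perfect hulls of $\F_q\ls{t}$ and $\ol{\F}_p\ls{t}$, and hence of $\Q_p(p^{1/p^\infty})$, $\Q_p(\zeta_{p^\infty})$ and $\Q_p^{\rm ab}$.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
The first test for the solvability of an equation over a global field $K$ is its solvability in every completion of $K$. Over a number field this test can be carried out by an algorithm, and one can even replace the equation by an arbitrary first-order sentence: Ax \cite{Ax} showed that the set of sentences true in all $\Q_p$ is decidable, as is the set of those true in almost all (that is, all but finitely many) $\Q_p$.

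For global function fields, Dittmann and Fehm obtained the following counterpart for existential sentences. We write $\Lring$ and $\Lval$ for the languages of rings and of valued fields, and $\Lring(K)$, $\Lval(K)$ when constants for the elements of $K$ are added.

\begin{theorem}[{\cite[Theorem 1.4]{DF}}]\label{thm:DF}
Let $K$ be a global function field.
\begin{enumerate}[$(i)$]
\item The existential $\Lval$-theories of all and of almost all completions of $K$ are decidable.
\item The existential $\Lval(K)$-theory of almost all completions of the perfect hull of $K$ is decidable.
\item The existential $\Lring(K)$-theory of almost all completions of $K$ is decidable.
\item Under a consequence {\rm(R4)} of resolution of singularities, the existential $\Lval(K)$-theories of all and of almost all completions of $K$ are decidable.
\end{enumerate}
\end{theorem}

This rests on work on the existential theory of $\F_q\ls{t}$ in \cite{DS,AF16,ADF}; for later developments around (R4) see \cite{AF26,Dit,KK}. In (ii), the case of \emph{all} completions was left open, even under (R4), because it contains the problem of deciding the existential theory of the perfect hull $\F_q\ls{t}^\perf$ with a constant for $t$ \cite[Remark 4.8]{DF}.

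We settle this case and also remove the restriction to existential sentences. For the perfect hull, Ax's theorem thus holds in full:

\begin{theorem}\label{thm:main}
Let $K$ be a global function field. The full first-order $\Lval(K)$-theory of
\begin{enumerate}[$(a)$]
\item {\em all} completions of the perfect hull of $K$,
\item {\em almost all} completions of the perfect hull of $K$,
\item {\em any single} completion of the perfect hull of $K$
\end{enumerate}
is decidable. If a sentence holds in almost all of these completions, the list of exceptions can be computed. The theories do not change if one takes the perfect hulls of the completions of $K$ instead.
\end{theorem}

\begin{corollary}
It is decidable whether a system of polynomial equations and inequations over a global function field $K$ is solvable in a purely inseparable extension of each completion of $K$.
\end{corollary}

Theorem \ref{thm:main} contains Theorem \ref{thm:DF}(ii). It also contains (i), since $\F_q\ls{t}^\perf$ is the union of a chain of copies of $\F_q\ls{t}$ and so has the same existential $\Lval$-theory. It does not remove (R4) from (iv), which concerns the imperfect completions themselves; see Remark \ref{rem:imperfect}.

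The heart of the matter is local. We prove an Ax--Kochen--Ershov principle (Theorem \ref{thm:AKE}) for a class of perfect henselian fields that do have defect extensions, with the following consequence.

\begin{theorem}\label{thm:local}
Let $k$ be a perfect field of characteristic $p>0$. The $\Lval(t)$-theory of $k\ls{t}^\perf$ depends only on the $\Lring$-theory of $k$, and is decidable if the latter is. In particular, $\F_q\ls{t}^\perf$ and $\ol{\F}_p\ls{t}^\perf$ are decidable in $\Lval(t)$.
\end{theorem}

The decidability of these two perfect hulls had been conjectured, see the introduction of \cite{Kartas}. Kartas \cite[Corollary A]{Kartas} proved that the decidability of $\F_p\ls{t}^\perf$ in $\Lval(t)$ implies that of the first two fields below, and the decidability of $\ol{\F}_p\ls{t}^\perf$ in $\Lval(t)$ that of the third. We therefore obtain:

\begin{corollary}
The $\Lval$-theories of $\Q_p(p^{1/p^\infty})$, of $\Q_p(\zeta_{p^\infty})$, and of the maximal abelian extension $\Q_p^{\rm ab}$ of $\Q_p$ are decidable.
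\end{corollary}

The closest earlier work on $k\ls{t}^\perf$ is that of Jahnke and Kartas \cite{JK}, extended in \cite{JS,JKV}. They pass to a coarsening of the valuation on an ultrapower, which is tame, so that Kuhlmann's theory \cite{Kuh} applies. This yields Ax--Kochen--Ershov principles relative to the ring $\OO/t\OO$, whose theory however remained unknown. We borrow their coarsening. Our new step is to show that embeddings into the resulting tame field can be constructed with a \emph{prescribed} effect on absolute Galois groups. This makes $k\ls{t}^\perf$ behave like a pseudo-algebraically closed (PAC) field, and the back-and-forth argument is then modelled on the one of Jarden and Kiehne \cite{JaKi} for PAC fields (see \cite[\S20.2--20.3]{FJ}, and \cite{Hong} for valued PAC fields).

Section \ref{sec:notation} collects the results we quote. Section \ref{sec:amalgam} amalgamates valued fields compatibly with a group action, and Section \ref{sec:embedding} derives the embedding result from this. Theorems \ref{thm:local} and \ref{thm:main} are proven in Sections \ref{sec:local} and \ref{sec:global}, in both cases by way of explicit axioms.

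\section{Notation and preliminaries}
\label{sec:notation}

\noindent
From now on all fields have characteristic $p>0$. We write $\ol{F}$ for an algebraic closure and $F^\perf$ for the perfect hull of $F$. For a valuation $v$ on $F$ we denote by $\OO_v$, $vF$, $Fv$ and $F^h$ the valuation ring, value group, residue field and henselisation, and by $av$ the residue of $a\in\OO_v$. Valuations with the same valuation ring are identified. A finite extension of henselian fields is \emph{unramified} if its residue field extension is separable of the same degree. Our reference for valuation theory is \cite{EP}.

Let $(F,v)$ be perfect and henselian, with absolute Galois group $G_F$. The inertia group $I_F$ is the kernel of the surjection $G_F\to G_{Fv}$. The ramification group $R_F$ is the unique Sylow pro-$p$ subgroup of $I_F$, and
\begin{equation}\label{eq:tame}
 I_F/R_F\;\cong\;\prod_{\ell\neq p}\Z_\ell^{r_\ell},\qquad r_\ell=\dim_{\F_\ell}(vF/\ell vF),
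\end{equation}
see \cite[Chapter 5]{EP}. We call an extension $F/C$ of perfect henselian valued fields \emph{inertially regular} if the restriction map $I_F\to I_C$ is surjective. This property is transitive, and it is automatic if $C$ is trivially valued. For monic $f\in F[X]$ let $e_F(f)$ be the order of the inertia group of the splitting field of $f$ over $F$. For monic $f\in C[X]$ we always have $e_F(f)\leq e_C(f)$, and $F/C$ is inertially regular if and only if equality holds for all such $f$. It is enough to test a family of $f$ whose splitting fields are cofinal among the finite extensions of $C$.

Galois extensions $F'/F$ of bounded degree, together with their automorphisms, are coded by tuples from $F$ in the usual way. The valuation ring of $F'$ consists of the elements with norm in $\OO_v$. Statements about such extensions, their valuations and their inertia groups therefore translate effectively into $\Lval$-formulas. In particular, ``$e_F(f)=e$'' is a first-order condition on the coefficients of $f$, and so \emph{elementary extensions are inertially regular}.

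Let $k$ be perfect. By a \emph{$t$-adic field over $k$} we mean a perfect henselian valued subfield $F$ of the completion of $k\ls{t}^\perf$ that contains $k(t)$. Examples are $(k(t)^h)^\perf$, $k\ls{t}^\perf$ and the completion itself. All such $F$ have value group $\Z[1/p]$, residue field $k$ and the same completion. By Krasner's lemma, $(G_F,I_F)$ is then the absolute Galois group of $k\ls{t}$ with its inertia subgroup.

We need two theorems from \cite{Kuh}. The first combines inertial generation and henselian rationality, in the special case of an algebraically closed base.

\begin{theorem}[{\cite[Theorems 1.9 and 1.10]{Kuh}}]\label{thm:generation}
Let $(A_0,v)$ be a finitely generated extension of transcendence degree $1$ of an algebraically closed valued field $(D,v)$. There is $y\in A_0\setminus D$ such that $A_0^h/D(y)^h$ is finite and unramified. If $A_0v\neq Dv$, one can take $y$ with $v(y)=0$ and $yv\notin Dv$. If $vA_0\neq vD$, one can take $y$ with $v(y)\notin vD$.
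\end{theorem}

\begin{theorem}[{\cite[Theorem 1.4]{Kuh}}]\label{thm:tame}
Let $(N,w)$ be a perfect henselian nontrivially valued field with trivial inertia group. Then $(N,w)$ is existentially closed in every valued field extension that has the same residue field.
\end{theorem}

\noindent
This is a special case of the existential Ax--Kochen--Ershov principle for tame fields: $(N,w)$ is tame, and $wN$ is nontrivial and divisible, hence existentially closed in every ordered abelian group containing it.

Finally, a field of characteristic $p$ has $p$-cohomological dimension at most $1$, which we use in the following form.

\begin{theorem}[{\cite[II.2.2 Proposition 3, I.3.4 Proposition 16]{Serre}}]\label{thm:cd}
Let $G$ be the absolute Galois group of a field of characteristic $p$, and $J$ a closed normal pro-$p$ subgroup of a profinite group $H$. Every continuous homomorphism $G\to H/J$ lifts to a continuous homomorphism $G\to H$.
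\end{theorem}

\section{Equivariant amalgamation of valued fields}
\label{sec:amalgam}

\noindent
In this section $(A,v)$ and $(B,v)$ are extensions of a valued field $(D,v)$, the fields $D$ and $A$ are algebraically closed, and $\iota\colon Av\to Bv$ is a $Dv$-embedding. We write $AB$ for the fraction field of the domain $A\otimes_DB$.

An \emph{$\iota$-amalgam} is a valuation $u$ on $AB$ that extends the valuations of $A$ and $B$, has residue field $Bv$, and induces the map $\iota$ on $Av$. A \emph{symmetry} is a pair $(\sigma,\tau)$ of automorphisms of $A$ and $B$ with $v\circ\sigma=v$ and $v\circ\tau=v$, which restrict to the same automorphism of $D$ and satisfy $\iota\circ\sigma=\tau\circ\iota$ on $Av$. Symmetries act on $AB$ and permute the $\iota$-amalgams.

The following lemma singles out one amalgam by placing $A$ in generic position over $B$, in the spirit of the generic types of \cite{HHM}.

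\begin{lemma}\label{lem:onestep}
If $B$ is algebraically closed and ${\rm trdeg}(A/D)=1$, then some $\iota$-amalgam is fixed by all symmetries.
\end{lemma}

\begin{proof}
We begin with two observations.
\begin{enumerate}[(F1)]
\item If $z\neq0$ lies in a valued extension of $B$ and its value is not in the divisible group $vB$, then the value of a polynomial in $B[z]$ is the least value of its monomials. So $B(z)$ has residue field $Bv$, and its valuation is determined by the cut that the value of $z$ makes in $vB$. Every cut, including the two improper ones, occurs.
\item Let $y\in A\setminus D$. Every valuation on $B(y)$ that extends those of $B$ and $D(y)$, has residue field $Bv$ and induces $\iota$ on $D(y)v$ extends to an $\iota$-amalgam.
\end{enumerate}
To see (F2), extend the valuation to $\ol{B(y)}$, which keeps the residue field $Bv$. By the conjugacy of extensions of a valuation, $A=\ol{D(y)}$ embeds into $\ol{B(y)}$ over $D(y)$ as a valued field. Every automorphism of $Av$ over $D(y)v$ lifts to an automorphism of $(A,v)$ over $D(y)$, so we can make this embedding induce $\iota$. The images of $A$ and $B$ are algebraically independent, hence linearly disjoint, over the algebraically closed field $D$, so they generate a copy of $AB$.

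As ${\rm trdeg}(A/D)=1$, exactly one of the three cases below occurs. In each we define a set $Y\subseteq A\setminus D$ and a notion of \emph{generic} $\iota$-amalgam which is preserved by symmetries. We show that a generic $\iota$-amalgam exists, and that any two agree on $B(y)$ for every $y\in Y$.

\smallskip
\emph{Case 1: $Av\neq Dv$ and $vA=vD$.}
Let $Y=\{y\in A: v(y)=0,\ yv\notin Dv\}$. Call $u$ generic if $u(y-b)<\beta$ for all $y\in Y$, $b\in B$ and $0<\beta\in vB$. If $u$ is generic, $y\in Y$ and $bv=\iota(yv)$, then $u(y-b)$ is positive and below all positive elements of $vB$. So $u|_{B(y)}$ is determined by (F1).

For existence, fix $y_0\in Y$ and $b_0\in B$ with $b_0v=\iota(y_0v)$, and give $y_0-b_0$ a positive value $\gamma$ below all positive elements of $vB$. Then $y_0$ has residue $\iota(y_0v)$, which is transcendental over $Dv$. So on $D(y_0)$ we obtain the Gauss valuation, which is $v$, and (F2) yields an $\iota$-amalgam $u$. Let $u'$ be the coarsening of $u$ by the convex hull of $\Z\gamma$. This convex subgroup meets $vB\supseteq vA$ trivially, so $u'$ still extends the valuations of $A$ and $B$. We have $u'(y_0-b)\leq0$ for all $b\in B$, so $y_0u'$ does not lie in the algebraically closed field $Bu'$. For $y\in Y$, the residue $y_0u'$ is algebraic over $Du'(yu')$, so also $yu'\notin Bu'$. Hence $u'(y-b)\leq0$ for all $b\in B$, and $u$ is generic.

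\smallskip
\emph{Case 2: $vA\neq vD$ and $Av=Dv$.}
Let $Y=\{y\in A^\times:v(y)\notin vD\}$. Fix $y_0\in Y$ and a cut of $vB$ that induces on $vD$ the cut of $v(y_0)$. Call $u$ generic if $u(y_0)$ is not in $vB$ and realises this cut. Symmetries preserve this condition because they preserve values. Existence follows from (F1) and (F2). For $y\in Y$ we have $v(y)=rv(y_0)+\delta$ with $r\in\Q^\times$ and $\delta\in vD$. So for generic $u$ the value $u(y)$ is not in $vB$, its cut is determined, and (F1) determines $u|_{B(y)}$.

\smallskip
\emph{Case 3: $vA=vD$ and $Av=Dv$.}
Let $Y=A\setminus D$. For $y\in Y$ the set $S_y=\{v(y-d):d\in D\}\subseteq vD$ has no maximum. Call $u$ generic if
\begin{equation}\label{eq:generic}
 u(y-b)<\beta\quad\text{for all $y\in Y$, $b\in B$ and $\beta\in vB$ with $\beta>S_y$.}
\end{equation}
Let $u$ be any valuation on $AB$ that extends those of $A$ and $B$ and satisfies \eqref{eq:generic}, and let $y\in Y$. Suppose first that some $b\in B$ has $v(b-d)=v(y-d)$ for all $d\in D$. Then $u(y-b)>S_y$. Together with \eqref{eq:generic} this shows that $u(y-b)\notin vB$ and determines its cut, so (F1) applies. Otherwise, for each $b\in B$ choose $d,d'\in D$ with $v(b-d)\neq v(y-d)$ and $v(y-d')>v(y-d)$. Then $u(y-b)\leq v(y-d)<v(y-d')$, so $(y-b)/(d'-b)$ is a unit with residue $1$; and $B(y)^\times$ is generated by $B^\times$ and the elements $y-b$. In both situations $u|_{B(y)}$ is determined and has residue field $Bv$. As $AB/B(y)$ is algebraic, $u$ is automatically an $\iota$-amalgam.

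For existence, fix $y_0\in Y$. The sets $\{c\in D:v(y_0-c)>v(y_0-d)\}$, for $d\in D$, are nonempty and form a chain. Let $\UU$ be an ultrafilter on the set $D$ containing them, and let $y^*$ be the class of the identity map in the ultrapower $D^\UU$. Then $v(y^*-d)=v(y_0-d)$ for all $d\in D$. So $y_0\mapsto y^*$ embeds $D(y_0)$ into $D^\UU$ over $D$ as a valued field, and this embedding extends to $A$ since $D^\UU$ is algebraically closed. We now view both $A$ and $B$ inside $B^\UU$. Suppose that $v(y-b)\geq\beta$ with $y\in Y$, $b\in B$ and $S_y<\beta\in vB\cup\{\infty\}$. Since $y\in D^\UU$, {\L}o\'s's theorem gives $d\in D$ with $v(d-b)\geq\beta$. Then $v(y-d)\geq\beta$, a contradiction. The case $\beta=\infty$ shows that $y_0\notin B$, so $A$ and $B$ generate a copy of $AB$ in $B^\UU$. The other cases give \eqref{eq:generic}.

\smallskip
It remains to show in all three cases that the generic $\iota$-amalgam $u$ is unique, for then all symmetries fix it. The field $A$ is the directed union of the finitely generated extensions $A_0$ of $D$ that meet $Y$. Given such an $A_0$, Theorem \ref{thm:generation} provides $y\in Y$ with $A_0^h=D(y)^h(z)$, where $z$ is a root of a monic polynomial $f$ over the valuation ring of $D(y)^h$ and $zv$ is a simple root of the reduction of $f$. In the henselisation of $(AB,u)$, the element $z$ is the only root of $f$ with residue $\iota(zv)\in Bv$, and by Hensel's lemma it lies in $B(y)^h$. Thus $A_0B\subseteq B(y)^h$, and neither the valued field $B(y)^h$ nor this embedding depends on $u$. Hence $u$ is determined on $A_0B$, and therefore on $AB$.
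\end{proof}

\begin{proposition}\label{prop:amalgam}
Suppose that $Bv$ is algebraically closed and that a group $G$ acts by symmetries, with finite orbits on $A$ and on $B$. Then there is a $G$-invariant $\iota$-amalgam.
\end{proposition}

\begin{proof}
As $A$ is algebraic over the fixed field $A^G$, there is a transcendence basis $(x_j)_{j<\kappa}$ of $A/D$ inside $A^G$. For $i\leq\kappa$, the algebraic closure $A_i$ of $D(x_j:j<i)$ in $A$ is $G$-stable. We construct a chain of $G$-invariant amalgams $u_i$ on the fields $A_iB$, with respect to the restrictions of $\iota$. We start with the valuation of $B$ and take unions at limit ordinals.

Given $u_i$, extend it to $B'=\ol{A_iB}$; the residue field remains $Bv$. The group $G$ acts on the ordered group $u_i(A_iB)$ with finite orbits, hence trivially. So each element of $G$ extends from $A_iB$ to an automorphism of $B'$ that preserves values. Together with its action on $A_{i+1}$, this is a symmetry for the extensions $A_{i+1}$ and $B'$ of $A_i$. Let $u_{i+1}$ be the restriction to $A_{i+1}B$ of the amalgam that Lemma \ref{lem:onestep} provides for these extensions. It is $G$-invariant, has residue field $Bv$ and induces $\iota$.
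\end{proof}

\section{Embeddings with prescribed Galois action}
\label{sec:embedding}

\noindent
Let $T_0$ be the $\Lval$-theory of valued fields $(F,v)$ of characteristic $p$ with the following properties.
\begin{enumerate}[({A}1)]
\item $F$ is perfect and $v$ is henselian.
\item $(vF:\ell vF)=\ell$ for every prime $\ell\neq p$, and for every $n\geq1$ there is an element of $nvF$ strictly between any two distinct elements of $vF$.
\item For every finite Galois extension $F'/F$ and every $0<\gamma\in vF$ there is $b\in F'$ with ${\rm Tr}_{F'/F}(b)=1$ and $v(b)>-\gamma$.
\end{enumerate}
The next lemma is a version of the coarsening argument of \cite{JK}.

\begin{lemma}\label{lem:coarsening}
If $(N,v)\models T_0$ and $w\neq v$ is a coarsening of $v$, then the inertia group of $(N,w)$ is trivial.
\end{lemma}

\begin{proof}
The valuation $w$ is henselian, and $wN=vN/\Delta$ for a convex subgroup $\Delta\neq0$. By (A2) this group is divisible, so the inertia group of $w$ is pro-$p$ by \eqref{eq:tame}. Let $N'/N$ be finite Galois, with inertia group $I$ with respect to $w$. Applying (A3) with $\gamma\in\Delta$ gives $b\in N'$ of trace $1$ with $w(b)\geq0$. The $w$-residue of $\sigma b$ depends only on the coset $I\sigma$, so $1$ is a multiple of $|I|$ in $N'w$. Hence $p\nmid|I|$, and $I=1$.
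\end{proof}

\begin{proposition}\label{prop:embedding}
Let $(N,v)$ be an $\aleph_1$-saturated model of $T_0$, let $(E,v)$ be a countable perfect henselian valued field, and let $C$ be a common perfect henselian valued subfield. View $\ol{C}$ as a subfield of both $\ol{E}$ and $\ol{N}$. Let $\iota\colon\ol{E}v\to\ol{N}v$ be a $\ol{C}v$-embedding and $\phi\colon G_N\to G_E$ a continuous homomorphism such that $\phi(I_N)=I_E$ and
\begin{equation}\label{eq:compatible}
 \phi(\sigma)|_{\ol{C}}=\sigma|_{\ol{C}}\quad\text{and}\quad\iota\circ\phi(\sigma)=\sigma\circ\iota\qquad\text{for all }\sigma\in G_N.
\end{equation}
Then there is a $C$-embedding $g\colon(E,v)\to(N,v)$ that induces $\iota$ on $Ev$ and for which $N/g(E)$ is inertially regular.
\end{proposition}

\begin{proof}
\emph{Step 1: Coarsening.}
The group $vN$ is nontrivial and $p$-divisible. By saturation there is $0<\gamma\in vN$ such that $\Z\gamma$ is bounded in $vN$ and lies below all positive elements of $vC$. Let $w$ be the coarsening of $v$ on $\ol{N}$ by the convex hull of $\Z\gamma$. Then $w$ is nontrivial on $N$ and agrees with $v$ on $\ol{C}$. By Lemma \ref{lem:coarsening}, Theorem \ref{thm:tame} applies to $(N,w)$.

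Let $\bar v$ be the valuation that $v$ induces on $\ol{N}w$. The field $(Nw,\bar v)$ is perfect and henselian with residue field $Nv$, and $\bar v$ is trivial on $Cw$. Let $k$ be a maximal subfield of its valuation ring containing $Cw$. Then $k$ is perfect and $Nv$ is algebraic over the image of $k$, so by Hensel's lemma $k$ maps isomorphically onto $Nv$. The algebraic closure of $k$ in $\ol{N}w$ contains $\ol{C}w$ and maps isomorphically and $G_N$-equivariantly onto $\ol{N}v$. The inverse map is an equivariant section $s\colon\ol{N}v\to\ol{N}w$ of the residue map of $\bar v$, with $s(cv)=cw$ for all $c$ in the valuation ring of $\ol{C}$.

\emph{Step 2: Amalgamation.}
Consider $D=\ol{C}$, $A=(\ol{E},v)$ and $B=(\ol{N},w)$ with the embedding $s\circ\iota$. By \eqref{eq:compatible}, $G_N$ acts by the symmetries $(\phi(\sigma),\sigma)$. Proposition \ref{prop:amalgam} gives a $G_N$-invariant $(s\circ\iota)$-amalgam $u$ on $\Omega=AB$. The fixed field $N'=\Omega^{G_N}$ contains $E$ and $N$. Its residue field is a subfield of $\ol{N}w$ fixed by $G_N$, hence equals $Nw$. By Theorem \ref{thm:tame}, $(N,w)$ is existentially closed in $(N',u)$. So there is an $N$-embedding
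$$
 j\colon(N',u)\longrightarrow(N^*,w^*),
$$
where $(N^*,v^*,w^*)$ is a sufficiently saturated elementary extension of $(N,v,w)$.

For $a\in E$ with $v(a)\geq0$ we have $\iota(av)\in Nv$ by \eqref{eq:compatible}. Choose $b_a\in N$ with $w$-residue $s(\iota(av))$; then $b_a\in\OO_v$ and $b_av=\iota(av)$. From $u(a-b_a)>0$ we get $w^*(j(a)-b_a)>0$, and therefore
\begin{equation}\label{eq:residues}
 v^*(j(a)-b_a)>0.
\end{equation}
Thus $j$ maps the valuation ring of $E$ and its maximal ideal into those of $v^*$. So $j|_E$ is an embedding $(E,v)\to(N^*,v^*)$, and it induces $\iota$.

\emph{Step 3: The Galois action.}
The action of $G_N$ on $\Omega$ is $\ol{N}$-semilinear with open stabilisers, so $\Omega=N'\otimes_N\ol{N}$ by Galois descent. Hence $j$ extends to an $\ol{N}$-embedding $j\colon\Omega\to\ol{N^*}$ with $\sigma\circ j=j\circ\sigma|_{\ol{N}}$ for all $\sigma\in G_{N^*}$. In particular,
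$$
 \sigma(j(a))=j\big(\phi(\sigma|_{\ol{N}})(a)\big)\qquad\text{for all }a\in\ol{E}.
$$
So if we identify $\ol{E}$ with $j(\ol{E})$, the restriction map $G_{N^*}\to G_E$ is the restriction to $G_N$ followed by $\phi$. The elementary extension $(N^*,v^*)$ of $(N,v)$ is inertially regular, and $\phi(I_N)=I_E$. Therefore $(N^*,v^*)$ is inertially regular over $j(E)$.

\emph{Step 4: Return to $N$.}
By saturation, the $\Lval$-type of $(j(a))_{a\in E}$ in $(N^*,v^*)$ over the countable set consisting of $C$ and the $b_a$ is realised in $(N,v)$, say by $(g(a))_{a\in E}$. Then $g$ is a $C$-embedding of valued fields, and it induces $\iota$ by \eqref{eq:residues}. The type also records that $e_{N^*}(j(f))=e_E(f)$ for all monic $f\in E[X]$, so $N/g(E)$ is inertially regular.
\end{proof}

\section{The theory of the perfect hull of $k\ls{t}$}
\label{sec:local}

\noindent
To produce the homomorphism $\phi$ of Proposition \ref{prop:embedding} we need one more axiom, which says that wild ramification is abundant. Let $T_1$ be $T_0$ together with the following.
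\begin{enumerate}[({A}1)]
\setcounter{enumi}{3}
\item For every finite Galois extension $F'/F$ and every epimorphism $H\to\Gal(F'/F)$ of finite groups whose kernel $P$ is a $p$-group, the restriction map $G_F\to\Gal(F'/F)$ lifts to a continuous homomorphism $\phi\colon G_F\to H$ with $P\subseteq\phi(I_F)$.
\end{enumerate}
Such a $\phi$ is surjective, so (A4) asks for a Galois extension of $F$ with group $H$ whose inertia group contains $P$. By Section \ref{sec:notation}, $T_1$ has a computable set of axioms. For local fields, (A4) reflects the known structure of the ramification group \cite{Koch}; we include a direct proof.

\begin{lemma}\label{lem:models}
Every $t$-adic field $F$ over a perfect field $k$ is a model of $T_1$.
\end{lemma}

\begin{proof}
(A1) and (A2) are clear. For (A3), take any $b\in F'$ of trace $1$. Its $p^n$-th root also has trace $1$, and has value $v(b)/p^n$.

Since (A4) depends only on the pair $(G_F,I_F)$, we may verify it for $F=k\ls{t}$, with absolute Galois group $G$ and inertia group $I$. We use induction on $|P|$, the case $P=1$ being trivial. If $1\neq P_0\subsetneq P$ is normal in $H$, we lift first to $H/P_0$ and then to $H$. So let $P$ be a minimal normal subgroup of $H$. It is then an $\F_p$-vector space on which $G$ acts through $\Gal(F'/F)$. Let $I'$ be the inertia group of $F'$. For any lift $\phi$, the subgroup $\phi(I')$ of $P$ is normal in $H=P\phi(G)$, hence trivial or equal to $P$. By Theorem \ref{thm:cd} there is a lift $\phi_0$, and we are done unless $\phi_0(I')=1$. In that case it suffices to find a continuous cocycle $z\colon G\to P$ that does not vanish on $I'$, and to take $\phi=z\phi_0$.

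Let $G$ act diagonally on $V=P\otimes_{\F_p}F^{\rm sep}$. The map $\wp\colon V\to V$ induced by $x\mapsto x^p-x$ is equivariant and surjective, with kernel $P$. By Galois descent there is $0\neq d\in V^G$. Fix a basis of $P$, and let $a\in F'$ be a nonzero coordinate of $d$. Write $F'=k'\ls{s}$, so that the maximal unramified extension of $F'$ lies in $\ol{k}\ls{s}$, and let $\partial=s\frac{d}{ds}$. As $F'/F$ is separable, $\partial t\neq0$. Replacing $d$ by $td$ if necessary, we can thus assume that $\partial a\neq0$.

For $m\geq1$ choose $x\in V$ with $\wp(x)=t^{-pm}d$, and consider the cocycle $z(\sigma)=\sigma x-x\in P$. If $z$ vanishes on $I'$, then $I'$ fixes the coordinates of $x$, so $t^{-pm}a=y^p-y$ for some $y\in\ol{k}\ls{s}$. Normalise $v(t)=1$. If $pm>v(a)$, then $v(y)=v(a)/p-m$, and $t^{-pm}\partial a=-\partial y$ gives
$$
 v(\partial a)-pm\;=\;v(\partial y)\;\geq\;v(y)\;=\;v(a)/p-m.
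$$
This fails for large $m$, and for such $m$ the cocycle $z$ is as required.
\end{proof}

\begin{lemma}\label{lem:lifting}
Let $(N,v)$ be an $\aleph_1$-saturated model of $T_1$, and let $J$ be a closed normal pro-$p$ subgroup of a second countable profinite group $H$. Every continuous homomorphism $\psi\colon G_N\to H/J$ lifts to a continuous homomorphism $\phi\colon G_N\to H$ with $J\subseteq\phi(I_N)$.
\end{lemma}

\begin{proof}
Shrinking $H$, we can assume that $\psi$ is surjective. Let $U_0\supseteq U_1\supseteq\dots$ be open normal subgroups of $H$ with trivial intersection.

Suppose first that $J$ is finite. We may then assume that $U_0\cap J=1$, so that
$$
 H=H/J\times_{H/JU_0}H/U_0\quad\text{and}\quad H/U_n=H/JU_n\times_{H/JU_0}H/U_0.
$$
Let $\psi_n\colon G_N\to H/JU_n$ be induced by $\psi$. The lifts $\phi$ of $\psi$ to $H$, and likewise the lifts of $\psi_n$ to $H/U_n$, correspond bijectively to the lifts $\chi\colon G_N\to H/U_0$ of $\psi_0$. By (A4), for each $n$ there is a surjective $\chi$ whose associated $\phi$ satisfies
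\begin{equation}\label{eq:leveln}
 J\subseteq\phi(I_N)U_n,
\end{equation}
and then \eqref{eq:leveln} also holds for all smaller $n$. A surjection $\chi$ is a Galois extension of $N$ together with an identification of its group with $H/U_0$, so it is coded by a tuple from $N$ of fixed length. That $\chi$ lifts $\psi_0$ and satisfies \eqref{eq:leveln} is a statement about the Galois group and the inertia group of the compositum of the finite extensions belonging to $\chi$ and $\psi_n$. It is therefore a first-order condition on this tuple, with parameters coding $\psi_n$. By saturation, one $\chi$ satisfies all these conditions. Since $\phi(I_N)$ is closed, it then contains $J$.

In general, take $U_0=H$ and put $J_n=J\cap U_n$. Starting from $\phi_0=\psi$, the finite case lifts $\phi_n\colon G_N\to H/J_n$ to $\phi_{n+1}\colon G_N\to H/J_{n+1}$ with $J_n/J_{n+1}\subseteq\phi_{n+1}(I_N)$. By induction $J/J_n\subseteq\phi_n(I_N)$ for all $n$, and we let $\phi=\varprojlim\phi_n$.
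\end{proof}

\begin{theorem}\label{thm:AKE}
Let $(F_1,v)$ and $(F_2,v)$ be models of $T_1$ that are inertially regular extensions of a perfect henselian valued field $C$. If $F_1v$ and $F_2v$ have the same $\Lring(Cv)$-theory, then $(F_1,v)$ and $(F_2,v)$ have the same $\Lval(C)$-theory.
\end{theorem}

\begin{proof}
Elementary extensions are inertially regular. So we can assume that $F_1$ and $F_2$ are $\aleph_1$-saturated and, replacing $C$ by an elementary substructure containing the constants of a given sentence, that $C$ is countable. Consider the valued field isomorphisms $C_1\to C_2$ between countable perfect henselian subfields $C_i\subseteq F_i$ such that both extensions $F_i/C_i$ are inertially regular and the induced map $C_1v\to C_2v$ is a partial elementary map from $F_1v$ to $F_2v$. The identity of $C$ is one of them, and it suffices to show that they form a back-and-forth system. By symmetry, and after renaming, we only have to extend the identity of $C$ to a given element of $F_1$.

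Let $E$ be a countable elementary substructure of $(F_1,v)$ containing $C$ and this element, and write $N=F_2$. Then $F_1/E$ is inertially regular, and so is $E/C$, since $I_{F_1}\to I_C$ factors through $I_E$. By saturation there is an elementary $Cv$-embedding $Ev\to Nv$, which we extend to $\iota\colon\ol{E}v\to\ol{N}v$. As $G_C\to G_{Cv}$ is surjective, we can identify the algebraic closures of $C$ in $\ol{E}$ and in $\ol{N}$ in such a way that $\iota$ is a $\ol{C}v$-embedding. If we find a continuous homomorphism $\phi\colon G_N\to G_E$ with \eqref{eq:compatible} and $\phi(I_N)=I_E$, then Proposition \ref{prop:embedding} gives the desired extension $E\to g(E)$.

Let $\Sigma$ be the set of primes $\ell\neq p$ for which $vC$ is $\ell$-divisible. With $\mu_n\subseteq\ol{C}$ the group of $n$-th roots of unity, put
$$
 Z=\prod_{\ell\in\Sigma}\varprojlim_n\mu_{\ell^n},\qquad Q=(Z\rtimes G_C)\times_{G_{Cv}}G_{Ev}.
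$$
The kernel of $Q\to G_{Ev}$ is $Z\times I_C$. For each $\ell\in\Sigma$ use (A2) to choose $\pi_\ell\in E^\times$ with $v(\pi_\ell)\notin\ell vE$, and choose a compatible system of $\ell$-power roots of $\pi_\ell$. This defines a Kummer cocycle $\kappa_E\colon G_E\to Z$, $\sigma\mapsto\big(\sigma(\pi_\ell^{1/\ell^n})/\pi_\ell^{1/\ell^n}\big)_{\ell,n}$. Define $\kappa_N\colon G_N\to Z$ in the same way. We obtain continuous homomorphisms
\begin{align*}
 \rho\colon G_E\to Q,&\qquad\sigma\mapsto\big((\kappa_E(\sigma),\sigma|_{\ol{C}}),\ \bar\sigma\big),\\
 \psi\colon G_N\to Q,&\qquad\sigma\mapsto\big((\kappa_N(\sigma),\sigma|_{\ol{C}}),\ \iota^{-1}\circ\bar\sigma\circ\iota\big),
\end{align*}
where $\bar\sigma$ denotes the induced automorphism of the residue field.

We claim that $\rho(I_E)=\psi(I_N)=Z\times I_C$. Both images project onto $I_C$ by inertial regularity. They project onto $Z$ because the $\ell$-th roots of the chosen elements are ramified. By \eqref{eq:tame} the profinite groups $Z$ and $I_C$ have coprime orders, and the claim follows.

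Consequently $\rho$ is surjective, and its kernel $J$ lies in $I_E$. Moreover, $\rho$ induces a surjection $I_E/R_E\to Z\times I_C/R_C$. By (A2) and \eqref{eq:tame} the source is $\prod_{\ell\neq p}\Z_\ell$, while the target has infinite pro-$\ell$ part for every $\ell\neq p$. Proper quotients of $\Z_\ell$ are finite, so this surjection is injective. Hence $J\subseteq R_E$ is a pro-$p$ group.

Since $E$ is countable, Lemma \ref{lem:lifting} gives $\phi\colon G_N\to G_E$ with $\rho\circ\phi=\psi$ and $J\subseteq\phi(I_N)$. The first property implies \eqref{eq:compatible}, and both together give $\phi(I_N)=\rho^{-1}(Z\times I_C)=I_E$.
\end{proof}

For a monic separable $f\in\F_p[t][X]$ let $e(f)$ be the ramification index of the zero of $t$ in the splitting field of $f$ over $\F_p(t)$. It can be computed from $f$ by the standard algorithms for global function fields, see e.g.\ \cite{Hess}. So the following axioms form a computable $\Lval(t)$-theory $T_2(t)$:
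$$
 T_1,\qquad 0<v(t)<\infty,\qquad e_F(f)=e(f)\ \text{ for every monic separable }f\in\F_p[t][X].
$$
Its models are precisely the models of $T_1$ that are inertially regular extensions of $(\F_p(t)^h)^\perf$, taken with the $t$-adic valuation.

\begin{corollary}\label{cor:local}
Let $F$ be a $t$-adic field over a perfect field $k$. The $\Lval$-theory of $F$ is axiomatised by $T_1$ and the statement that the residue field is a model of $\Th(k)$. The $\Lval(t)$-theory of $F$ is axiomatised by $T_2(t)$ and the same statement.
\end{corollary}

\begin{proof}
We have $F\models T_1$ by Lemma \ref{lem:models}. For $f$ as above, $e_F(f)$ is the ramification index of the splitting field of $f$ over $k\ls{t}$. This is at least $e(f)$, since $k\ls{t}$ and $\F_p(t)$ have the same value group, and the other inequality always holds. So $F\models T_2(t)$. The two axiom systems are complete by Theorem \ref{thm:AKE}, applied with $C=\F_p$ and with $C=(\F_p(t)^h)^\perf$.
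\end{proof}

A complete theory with a computable set of axioms is decidable, so Theorem \ref{thm:local} follows.

\begin{remark}
Taking $C=F_1$ in Theorem \ref{thm:AKE} shows that an extension of models of $T_1$ is elementary if and only if it is inertially regular and the extension of residue fields is elementary. This recovers the theorem of \cite{JK} that $(\F_p(t)^h)^\perf$ is an elementary substructure of $\F_p\ls{t}^\perf$.
\end{remark}

\begin{remark}
Axiom (A4) cannot be dropped from Corollary \ref{cor:local}. The field of Hahn series over $k$ with exponents in $\Z[1/p]$ is a model of $T_0$ with residue field $k$, but its ramification group is trivial. For the decidability of such tame fields see \cite{Kuh,Lis}.
\end{remark}

\section{The theory of all and of almost all completions}
\label{sec:global}

\noindent
Let $K$ be a global function field, $\PP_K$ its set of places, and $\hat{K}_v$ its completion at $v\in\PP_K$. As in \cite{DF} we fix a computable presentation of $K$. We use freely that one can list the places of $K$, compute the valuation, a uniformiser and the size of the residue field of each, and find the zeros and poles of a nonzero element as well as the finitely many places with $|Kv|\leq n$.

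Let $F_v$ denote either $(\hat{K}_v)^\perf$ or its completion, which is the completion of $K^\perf$ at $v$. If $\pi_v\in K$ is a uniformiser at $v$, then $\hat{K}_v=Kv\ls{\pi_v}$, so $F_v$ is a $\pi_v$-adic field over $Kv$. We consider the following $\Lval(K)$-theories of valued fields $(F,w)$.
\begin{enumerate}
\item[$T_v$] consists of $T_2(\pi_v)$ and the statements that $(F,w)$ extends $(K,v)$ and that $|Fw|=|Kv|$.
\item[$T_\infty$] consists of $T_1$ and the statements that $F$ extends $K$, that $w(c)=0$ for each $c\in K^\times$, that $Fw$ is a model of the theory of finite fields, and that $|Fw|>n$ for each $n$.
\end{enumerate}
The last two conditions say that $Fw$ is pseudofinite. The axioms of $T_v$ are computable uniformly in $v$, and those of $T_\infty$ are computable because the theory of finite fields is decidable \cite{Ax}.

\begin{proposition}\label{prop:single}
The theory $T_v$ axiomatises the $\Lval(K)$-theory of $F_v$. In particular, this theory is the same for both choices of $F_v$, and it is decidable uniformly in $v$.
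\end{proposition}

\begin{proof}
By Corollary \ref{cor:local}, $F_v\models T_v$. Every model of $T_v$ extends $C=(K^h)^\perf$, where $K^h$ is the henselisation at $v$, and has residue field $Cv$. As $K^h/\F_p(\pi_v)^h$ is finite and unramified, $C$ has the same inertia group as $(\F_p(\pi_v)^h)^\perf$. So every model of $T_v$ is inertially regular over $C$, and $T_v$ is complete by Theorem \ref{thm:AKE}.
\end{proof}

For the residue fields we use the following consequence of \cite[Theorems 20.5.4, 20.9.3, 20.9.4]{FJ}. Here a constant $c\in K$ is interpreted in $Kv$ as its residue, or as $0$ if $v(c)<0$.

\begin{lemma}[{\cite[Lemma 4.5]{DF}}]\label{lem:residue}
An $\Lring(K)$-sentence holds in almost all $Kv$ if and only if it holds in every pseudofinite field extending $K$, and it is decidable whether this is the case.
\end{lemma}

For each $v\in\PP_K$ fix, by the Riemann--Roch theorem, an element $z_v\in K^\times$ whose only zero is $v$.

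\begin{theorem}\label{thm:global}
Let $K$ be a global function field.
\begin{enumerate}[$(a)$]
\item The $\Lval(K)$-theory of {\em almost all} $F_v$ is axiomatised by $T_\infty$.
\item The $\Lval(K)$-theory of {\em all} $F_v$ is the theory of those models $(F,w)$ of $T_1$ that contain $K$, have finite or pseudofinite residue field, and satisfy $T_v$ whenever $w(z_v)>0$.
\item There is an algorithm that decides, given an $\Lval(K)$-sentence $\varphi$, whether $\{v\in\PP_K:F_v\not\models\varphi\}$ is finite, and if so lists this set.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{lem:models}, the only axioms of $T_\infty$ that can fail in some $F_v$ are $w(c)=0$ and $|Fw|>n$. The former fails only at the zeros and poles of $c$, the latter only where $|Kv|\leq n$. So from a proof of a sentence from $T_\infty$ we can compute a finite set of places outside of which this sentence holds in $F_v$.

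Every model of $T_\infty$ is an inertially regular extension of the trivially valued field $K^\perf$, whose elements are definable over $K$. By Theorem \ref{thm:AKE}, the $\Lval(K)$-theory of such a model is determined by the $\Lring(K)$-theory of its residue field. By compactness, for each $\Lval(K)$-sentence $\varphi$ there is therefore an $\Lring(K)$-sentence $\theta$ such that $T_\infty$ proves that $\varphi$ is equivalent to ``$Fw\models\theta$'', and we can find $\theta$ by enumerating proofs. For almost all $v$ we then have
\begin{equation}\label{eq:transfer}
 F_v\models\varphi\quad\Longleftrightarrow\quad Kv\models\theta.
\end{equation}

(a) We saw that consequences of $T_\infty$ hold in almost all $F_v$. Conversely, let $\varphi$ hold in almost all $F_v$. By \eqref{eq:transfer} and Lemma \ref{lem:residue}, $\theta$ holds in all pseudofinite fields extending $K$, so $\varphi$ follows from $T_\infty$.

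(b) Each $F_v$ has the listed properties. Conversely, let $(F,w)$ have them. If $w$ is trivial on $K$, then $Fw$ is infinite and $(F,w)\models T_\infty$. Otherwise $w$ restricts to a place $v$ of $K$, so $w(z_v)>0$ and $(F,w)\models T_v$. By (a) and Proposition \ref{prop:single}, in both cases $(F,w)$ satisfies every sentence that holds in all $F_v$.

(c) By \eqref{eq:transfer} and Lemma \ref{lem:residue} we can decide whether the set is finite. If it is, then by (a) a search will find a proof of $\varphi$ from $T_\infty$. This gives a finite set of places containing all exceptions, and we test each of them by Proposition \ref{prop:single}.
\end{proof}

Theorem \ref{thm:main} follows from Proposition \ref{prop:single} and Theorem \ref{thm:global}(c).

\begin{remark}
An $\Lring(K)$-sentence that holds in $Kv$ for a set of places of Dirichlet density $1$ holds in almost all $Kv$, see the proof of \cite[Lemma 4.5]{DF}. By \eqref{eq:transfer} the same is true for $\Lval(K)$-sentences and the fields $F_v$. So Theorem \ref{thm:main} is unchanged if ``almost all'' is understood in the sense of density.
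\end{remark}

\begin{remark}\label{rem:imperfect}
We have not been able to treat the imperfect fields $\hat{K}_v$. The decidability of their full theory remains open, as does the question whether Theorem \ref{thm:DF}(iv) holds without (R4). Perfectness is essential in Proposition \ref{prop:embedding}: we recover a field from the Galois action on its algebraic closure, and this action does not distinguish the field from its perfect hull.
\end{remark}

\end{document}
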